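\documentclass{amsart}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ep}{\varepsilon}

\begin{document}
\title[Lyapunov exponents in the critical Gevrey class]{On continuity of Lyapunov exponents for quasi-periodic cocycles of the critical Gevrey class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Lyapunov exponent of a one-frequency cocycle is known to be continuous in the Gevrey classes of order $s<2$ for strongly Diophantine frequencies, and it can be discontinuous for every $s>2$. The remaining case $s=2$ is settled: the exponents are continuous, and H\"older continuous wherever they are separated, for cocycles of any dimension and a set of frequencies containing all strongly Diophantine numbers. For frequencies of bounded type the same holds whenever the Fourier coefficients decay like $e^{-w(|k|)}$ with a regular weight such that $\int^\infty w^2(r)r^{-2}dr=\infty$. The proof adapts the argument behind Pavlov's theorem on finiteness of the discrete spectrum.

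Bibliography: 17 references.
\end{abstract}

\maketitle

\section{Introduction.}

Let $\T=\mathbb{R}/\mathbb{Z}$, and let $\alpha$ be an irrational number with continued fraction denominators $q_k$. A {\it cocycle} is a continuous map $A:\T\to GL_d(\mathbb{C})$. Its transfer matrices and its Lyapunov exponents $L_1\ge\dots\ge L_d$ are defined by
$$A_m(x)=A(x+(m-1)\alpha)\cdots A(x),$$
$$L_1(A)+\dots+L_i(A)=\lim_{m\to\infty}\frac1m\int_\T\log\|\wedge^iA_m(x)\|\,dx .$$
For analytic cocycles the exponents depend continuously on $A$ [1--3], and for $C^\infty$ cocycles they need not [4]. Between these two lie the Gevrey classes $G^s$, $s>1$, given by $\|\partial^jA\|_\infty\le C^{j+1}(j!)^s$, $j\ge0$. A subset of $G^s$ is called bounded if one constant $C$ serves for all its elements. The following results, due to Klein [5] and Cheng, Ge, You and Zhou [6], and to Ge, Wang, You and Zhao [7], respectively, locate the transition.

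\medskip
\noindent{\bf Theorem A.} {\it Let $1<s<2$, and let $\alpha$ be strongly Diophantine:
\begin{equation}\label{sdc}
\mathrm{dist}(j\alpha,\mathbb{Z})\ge\frac{b}{j\log^\tau(1+j)},\qquad j\ge1,
\end{equation}
for some $b>0$, $\tau>1$. Then $L_1$ is continuous in the space of $SL_2(\mathbb{R})$ cocycles of class $G^s$.}

\medskip
\noindent{\bf Theorem B.} {\it Let $s>2$, and let $\alpha$ be of bounded type, that is, $q_{k+1}=O(q_k)$. Then $L_1$ has a point of discontinuity in the space of $SL_2(\mathbb{R})$ cocycles of class $G^s$.}

\medskip
To our knowledge, the case $s=2$ has remained open for every irrational frequency. We show that it belongs to the continuous side.

\begin{theorem}\label{t1}
Let $\log(q_{k+1}/q_k)=O(k)$, and let $X$ be a bounded set of cocycles of class $G^2$ with the uniform metric. Then $L_1,\dots,L_d$ are continuous on $X$. If $A\in X$ and $L_i(A)>L_{i+1}(A)$, then $L_1+\dots+L_i$ is H\"older continuous in a neighborhood of $A$ in $X$.
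\end{theorem}

The arithmetic condition holds for every $\alpha$ subject to (\ref{sdc}), hence for almost all $\alpha$ and for all $\alpha$ of bounded type. By Theorem B the order $2$ cannot be raised.

Theorem \ref{t1} is a case of a more general statement. Let us call $w:[0,\infty)\to[0,\infty)$ a {\it weight} if $w(0)=0$, $w>0$ elsewhere, and for some $0<\gamma_1\le\gamma_2<1$ the function $w(r)r^{-\gamma_1}$ is nondecreasing and $w(r)r^{-\gamma_2}$ is nonincreasing. Denote by $\cP(w,M)$ the set of cocycles with
$$\sum_{k\in\mathbb{Z}}\|\hat A(k)\|\,e^{w(|k|)}\le M,$$
again with the uniform metric. The smoothness and the frequency enter through the quantities
$$\rho(t)=\frac{t}{w^{-1}(t)},\qquad \cB_k=\sum_{m\ge k}\frac1{q_m}\log\frac{2q_{m+1}}{q_m}.$$

\begin{theorem}\label{t2}
Suppose that the $\cB_k$ are finite and
\begin{equation}\label{main}
\sum_k\frac{\rho(q_k)}{\cB_k}=\infty .
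\end{equation}
Then both conclusions of Theorem $\ref{t1}$ hold for $X=\cP(w,M)$. Condition $(\ref{main})$ is satisfied, in particular, in the following cases:

{\rm(a)} $\alpha$ is of bounded type and $\int_1^\infty w^2(r)r^{-2}dr=\infty$;

{\rm(b)} $w(r)=br^{1/s}$ with $b>0$, $1<s<2$, and $\log q_{k+1}=O(q_k^{2-s})$.
\end{theorem}

Case (a) includes classes strictly larger than $G^2$, such as the one with $w(r)=(r/\log(e^2+r))^{1/2}$. Case (b) is the endpoint of a result of X. Wang [8], where continuity is obtained for $\log q_{k+1}=O(q_k^\eta)$ with $s+\eta<2$. The H\"older property extends the analytic results [1,17]; for $s<2$ the modulus of continuity found in [5] is $\exp(-|\log t|^\eta)$ with some $\eta<1$.

The obstacle at $s=2$ is the following. For $A\in G^s$ the function $n^{-1}\log\|A_n\|$ is close to a subharmonic one only in a strip of width $n^{1-s}$. The standard bound for its Riesz mass is therefore $n^{s-1}$, whereas averaging along an orbit can absorb only a mass $o(n)$.

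We get past this with the idea of Pavlov [9], which rests on Carleson's work [10], in the form given to it by Egorova and Golinskii for complex Jacobi matrices [11, \S3]. A function of class $G^2$ with a zero of infinite order is $O(e^{-b/t})$ at distance $t$ from that zero. Thus every dyadic scale takes a fixed amount from the integral of its logarithm, which is impossible for a perturbation determinant. In our problem the finite quantity is the total decrease of the finite-scale exponents. A Riesz mass of order $n$ takes a fixed amount from it, so the mass is $o(n)$ on some scales. We then prove that from such a scale on the mass stays {\it bounded}, uniformly over all nearby cocycles.

Several other ideas are borrowed. The Fourier truncation depending on the scale is Klein's [5], and our extension off the real line is in the spirit of Dyn'kin [13]. The slope of the complexified exponent is Avila's acceleration [12]. The search for horizontal lines on which the cocycle is dominated comes from Avila, Jitomirskaya and Sadel [3]. The avalanche principle, and its use for H\"older estimates, are due to Goldstein and Schlag [1]; the form without a restriction on the number of factors is that of Duarte and Klein [14].

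Section 2 extends the cocycles to a strip. Section 3 contains the argument of Pavlov type, which produces the first scale. In Section 4 we pass from this scale to the real line, and the theorems are derived in Section 5. Two elementary lemmas are proved in Appendix.

\section{Transfer matrices in a complex strip.}

For a cocycle $B$ put
$$u_m=\frac1m\log\|B_m\|,\qquad \varphi_m=2u_{2m}-u_m=\frac1m\log\frac{\|B_{2m}\|}{\|B_m\|}.$$
We start from a well known upper bound (cf. [15]).

\begin{lemma}\label{usc}
Given a cocycle $A$ and $\ep>0$, there are $\ep_1>0$ and $n_*$ such that $u_m\le L_1(A)+\ep$ on $\T$ for all $m\ge n_*$ and all $B$ with $\|B-A\|_\infty\le\ep_1$.
\end{lemma}
\noindent{\it Proof.} Fix $p$ with $p^{-1}\int\log\|A_p\|<L_1(A)+\ep/2$, and take $\ep_1$ so small that $\log\|B_p\|\le\log\|A_p\|+\ep p/4$. Cut $B_m$ into blocks of length $p$ in the $p$ possible ways and average. This gives
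$$u_m(x)\le\frac1{mp}\sum_{j<m}\log\|A_p(x+j\alpha)\|+\frac\ep4+O\Big(\frac pm\Big),$$
and the Birkhoff averages converge uniformly. \hfill$\square$

\medskip
In Sections 2--4 we assume (\ref{main}) and fix $M\ge1$ and $A\in\cP(w,M)$ with $d\ge2$ and $L_1(A)>L_2(A)$. Set
$$L=L_1(A),\qquad c=\tfrac1{10}\min\{L_1(A)-L_2(A),1\},\qquad\ep=c/10 .$$
The constants $C$ and those in $O(\cdot)$ depend only on $A,w,M,\alpha$. {\it The letters $n,N$ denote powers of two not less than $n_*$}, and sums over $n$ or $N$ run over such numbers. We enlarge $n_*$ finitely many times without mention.

Apply Lemma \ref{usc} to $A$ and to $\wedge^2A$. We obtain $\ep_1>0$ and $C_0\ge1$ such that every cocycle with $\|B-A\|_\infty\le\ep_1$ satisfies, for $m\ge n_*$,
\begin{equation}\label{up}
\|B^{\pm1}\|\le e^{C_0},\qquad u_m\le L+\ep,\qquad\frac1m\log\|\wedge^2B_m\|\le L+L_2(A)+\ep .
\end{equation}
Such cocycles will be called {\it admissible}. For them, and for all $m\ge1$,
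\begin{equation}\label{inv}
|u_m(x+\alpha)-u_m(x)|\le\frac{2C_0}m,\qquad\varphi_m(x)\le u_m(x+m\alpha).
\end{equation}

The next lemma is the avalanche principle. Its proof is in Appendix.

\begin{lemma}\label{ap}
Let $B$ be admissible and $\varphi_n\ge L-11\ep$ everywhere on $\T$. Then
\begin{align}
\varphi_{2n}(x)&=\tfrac12\big(\varphi_n(x+n\alpha)+\varphi_n(x+2n\alpha)\big)+O(e^{-5cn}),\label{ap1}\\
L_1(B)&=\int_\T\varphi_n(x)\,dx+O(e^{-5cn}).\label{ap2}
\end{align}
\end{lemma}

Let $\cU=\{B\in\cP(w,M):\|B-A\|_\infty\le\ep_1/2\}$. We extend $B\in\cU$ to the points $z=x+iy$ of the cylinder $\mathbb{C}/\mathbb{Z}$ by
$$B(z)=\sum_{k:\ 4\pi|ky|\le w(|k|)}\hat B(k)e^{2\pi ikz}.$$
From now on $u_m(z)$ and $\varphi_m(z)$ refer to this extension. It is not holomorphic, but it has good holomorphic approximations. Put
$$\Lambda=16C_0+4,\qquad D_n=w^{-1}(\Lambda n),\qquad\rho_n=\frac{\rho(\Lambda n)}{4\pi},$$
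$$B^{[n]}(z)=\sum_{|k|\le D_n}\hat B(k)e^{2\pi ikz},\qquad S(y)=\{z\in\mathbb{C}/\mathbb{Z}:|\im z|\le y\}.$$
Write $u_m^{[n]}$, $\varphi_m^{[n]}$ for the functions built from $B^{[n]}$. By the definition of a weight, $D_n$ grows at most like a power of $n$, and there are constants $T\ge4$ and $\vartheta<1$ with
\begin{equation}\label{reg}
T^{-1}\le\rho(2t)/\rho(t)\le\vartheta,\qquad t>0 .
\end{equation}

\begin{lemma}\label{ext}
Let $B\in\cU$. Then $\|B(x+iy)-B(x)\|\le C|y|$. For $|y|\le\rho_n$ the cocycles $B(\cdot+iy)$ and $B^{[n]}(\cdot+iy)$ are admissible, and
\begin{equation}\label{appr}
|u_m-u_m^{[n]}|\le e^{-n}\quad\mbox{on }S(\rho_n),\qquad m\le4n .
\end{equation}
If $B'\in\cU$ and $\|B-B'\|_\infty\le e^{-2\Lambda n}$, then the functions $u_m$ of $B$ and $B'$, $m\le4n$, also differ by at most $e^{-n}$ on $S(\rho_n)$.
\end{lemma}
\noindent{\it Proof.} For an index $k$ retained in the sum we have $|e^{-2\pi ky}-1|\le2\pi|ky|e^{w(|k|)/2}$, and for an omitted one $1<4\pi|ky|/w(|k|)$. Both bounds are at most $C|y|e^{w(|k|)}$, which gives the first claim.

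Since $w(r)/r$ decreases, all $|k|\le D_n$ are retained when $|y|\le\rho_n$. Hence on $S(\rho_n)$
$$\|B-B^{[n]}\|\le\sum_{|k|>D_n}\|\hat B(k)\|e^{w(|k|)/2}\le Me^{-\Lambda n/2},$$
and admissibility follows. On the same strip
$$\|B^{[n]}-B'^{[n]}\|\le(2D_n+1)e^{\Lambda n/2}\|B-B'\|_\infty\le Me^{-\Lambda n/2}.$$
Finally, let two admissible cocycles differ by at most $3Me^{-\Lambda n/2}$. Their products of length $m\le4n$ differ by at most $3Mme^{C_0m-\Lambda n/2}$ and have norms at least $e^{-C_0m}$. The relative error is thus at most $12Mne^{-2n}$. \hfill$\square$

\medskip
For a function $f$ on a strip denote
$$[f](y)=\int_\T\big(f(x+iy)+f(x-iy)\big)\,dx .$$
Let $v$ be a continuous subharmonic function, for instance $u_m^{[n]}$ on $S(\rho_n)$, and let $\mu=\Delta v$. Then $[v]$ is even and convex, hence nondecreasing for $y\ge0$, and
\begin{equation}\label{mass}
\mu(S(y_1))\le\frac{[v](y_2)-[v](y_1)}{y_2-y_1}\le\mu(S(y_2)),\qquad0\le y_1<y_2 .
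\end{equation}

Potentials will be estimated by means of the kernel and the orbit average
$$K_\sigma(z)=\sum_{m\in\mathbb{Z}}\log\Big(1+\frac{\sigma^2}{|z+m|^2}\Big),\qquad
\cE_Rf(z)=\frac1R\sum_{j=0}^{R-1}f(z+j\alpha).$$
Put $\beta_R=0$ if $R$ is one of the denominators, and $\beta_R=q_k^{-1}\log(2q_{k+1})$ if $q_k<R<q_{k+1}$. Since the $\cB_k$ are finite, $\beta_R\to0$ as $R\to\infty$.

\begin{lemma}\label{orb}
For $0<\sigma\le1$ and $R\ge1$
\begin{equation}\label{orb1}
\cE_RK_\sigma(x+iy)\le C(\sigma+\beta_R)+\frac1R\log\Big(1+\frac{\sigma^2}{y^2}\Big).
\end{equation}
The mean value of $\log(1+\sigma^2/y^2)$ over any interval of length $r\le\sigma$ is at most $5+2\log(\sigma/r)$.
\end{lemma}

This lemma is also proved in Appendix. The right hand side of (\ref{orb1}) does not depend on $x$, so a suitable choice of $y$ controls a potential on a whole horizontal line.

\section{Riesz masses and Pavlov's argument.}

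Let $e^{-cn}\le r\le\rho_n/4$ and $\omega\ge1$. We say that $B\in\cU$ has a {\it barrier of type} $(n,r,\ell,\omega)$ if there are $y_1\in[r,2r]$ and $y_2\in[3r,4r]$ with two properties:

(i) $\varphi_n\ge\ell$ at all points of the four lines $\im z=\pm y_1,\pm y_2$;

(ii) $\partial[u_{2n}]\le\omega$ and $\partial[\varphi_n]\le\omega$, where $\partial F=(F(y_2)-F(y_1))/(y_2-y_1)$.

\noindent By (\ref{mass}), the number $\omega$ plays the part of the Riesz mass between the lines.

The aim of this section is to find one barrier with small $\omega$ for $A$ itself, so here $B=A$. We work with the defect of submultiplicativity
$$g_n(z)=\tfrac12\big(u_n(z)+u_n(z+n\alpha)\big)-u_{2n}(z)\ge0$$
and the measures $\mu_n=\Delta u_n^{[n]}$. Let $\sigma_n=\rho_{4n}/2$. The following lemma is our counterpart of the finiteness of the logarithmic integral in [11, Lemma 3.2].

\begin{lemma}\label{pav}
There are positive measures $\nu_n$ on $S(\rho_{4n})$, of total masses $m_n$, such that $\mu_{2n}(S(\rho_{4n}))\le m_n$,
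\begin{equation}\label{gn}
g_n(z)\le2e^{-2n}+\int K_{\sigma_n}(z-\zeta)\,d\nu_n(\zeta),\qquad z\in S(\sigma_n),
\end{equation}
and
\begin{equation}\label{sum}
\sum_n\rho_nm_n<\infty .
\end{equation}
\end{lemma}
\noindent{\it Proof.} Let $F_n=[u_n]$. Then $|F_n|\le2C_0$ and $F_n-F_{2n}=[g_n]\ge0$. By (\ref{appr}), on $[0,\rho_n]$ the function $F_n$ is within $2e^{-n}$ of the convex nondecreasing function $[u_n^{[n]}]$. Put
$$t_n=F_n(\rho_n)-F_{2n}(\rho_{2n})+F_n(0)-F_{2n}(0)+20e^{-n}.$$
As $F_{2n}(\rho_{2n})\le F_n(\rho_{2n})$, we have
$$t_n\ge\big([u_n^{[n]}](\rho_n)-[u_n^{[n]}](\rho_{2n})\big)+\big(F_n(0)-F_{2n}(0)\big)+16e^{-n},$$
where all three terms are nonnegative. The series $\sum t_n$ telescopes, so it converges. By (\ref{mass}) and (\ref{reg}),
\begin{equation}\label{mu}
\mu_n(S(\rho_{2n}))\le Ct_n/\rho_n .
\end{equation}
Now let $0\le y\le\rho_{2n}$. Then (\ref{mass}) and (\ref{mu}) give $F_n(y)\le F_n(0)+Ct_n$, while $F_{2n}(y)\ge F_{2n}(0)-4e^{-2n}$. Hence
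\begin{equation}\label{gint}
[g_n](y)\le Ct_n,\qquad0\le y\le\rho_{2n}.
\end{equation}

Let $g_n^*$ be the defect $g_n$ computed for $A^{[2n]}$. On $S(\rho_{2n})$ it is nonnegative, it is within $2e^{-2n}$ of $g_n$, and $\Delta g_n^*\ge-\mu_{2n}$. Define
$$d\nu_n=\sigma_n^{-2}g_n^*\,dx\,dy+d\mu_{2n}\quad\mbox{on }S(\rho_{4n}).$$
By (\ref{mu}) and (\ref{gint}), $m_n\le C(t_n+t_{2n})/\rho_n$, which proves (\ref{sum}).

For $z\in S(\sigma_n)$ the disk $D$ with center $z$ and radius $\sigma_n$ lies in $S(\rho_{4n})$. Jensen's formula, averaged over the radii, yields
$$g_n^*(z)\le\frac1{\pi\sigma_n^2}\int_Dg_n^*\,dx\,dy+\frac1{2\pi}\int_D\log\frac{\sigma_n}{|z-\zeta|}\,d\mu_{2n}(\zeta).$$
On $D$ the kernel $K_{\sigma_n}(z-\zeta)$ is at least $\log2$ and at least $2\log(\sigma_n/|z-\zeta|)$. So (\ref{gn}) follows. \hfill$\square$

\medskip
We now set (\ref{sum}) against the divergence in (\ref{main}).

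\begin{lemma}\label{first}
Let $0<\delta<\ep/(4C_0)$. There are arbitrarily large $k$ with the following property. If $N$ is the power of two in $[q_k/\delta,2q_k/\delta)$ and $r_0=\rho_{4N}/8$, then $A$ has a barrier of type $(N,r_0,L-3\ep,\omega_0)$, where
\begin{equation}\label{small}
\omega_0\,(r_0+\cB_k)\le\delta .
\end{equation}
\end{lemma}
\noindent{\it Proof.} Put
$$\Omega_N=1+\sum_{n\le N}m_n\Big(1+\log\frac Nn\Big).$$
By (\ref{reg}) and (\ref{sum}),
$$\sum_N\rho_N\Omega_N\le\sum_N\rho_N+\sum_n\rho_nm_n\sum_{i\ge0}\vartheta^i(1+i)<\infty .$$
Let $N_k$ be the power of two attached to $q_k$. Since $q_{k+2}\ge2q_k$, each $N$ arises from at most two indices $k$. Also $\rho(q_k)/\rho_{N_k}$ is bounded for fixed $\delta$. Therefore $\sum_k\rho(q_k)\Omega_{N_k}<\infty$, and (\ref{main}) forces
$$\liminf_{k\to\infty}\cB_k\Omega_{N_k}=0 .$$
Let $k\to\infty$ along a sequence which realizes this limit, and write $q=q_k$, $N=N_k$, $\omega_0=2\Omega_N$. Since $\rho_N\Omega_N\to0$, inequality (\ref{small}) holds eventually. Since $\cB_k\ge q^{-1}\log2$, we also have $\Omega_N/q\to0$. The bounds $e^{-cN}\le r_0\le\rho_N/4$ follow from (\ref{reg}).

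Fix a power of two $n_0$, to be chosen independently of $k$. By the definition of $g_n$, on every horizontal line
$$\min\cE_qu_{2n}\ge\min\cE_qu_n-\max\cE_qg_n .$$
Iterate this for $n_0\le n\le N$ on a line $\im z=y$ with $|y|\le4r_0=\sigma_N$, and use (\ref{gn}) and (\ref{orb1}). We obtain
\begin{equation}\label{iter}
\min\cE_qu_{2N}\ge\min\cE_qu_{n_0}-C\sum_{n\ge n_0}(e^{-2n}+\rho_nm_n)-\frac{h(y)}q,
\end{equation}
where
$$h(y)=\sum_{n\le N}\int\log\Big(1+\frac{\sigma_n^2}{(y-\im\zeta)^2}\Big)d\nu_n(\zeta).$$

Choose $n_0$ so that the middle term of (\ref{iter}) is at most $\ep/4$ in modulus. Next, $\int_\T u_{n_0}\ge L$, the Birkhoff averages of $u_{n_0}$ converge uniformly on $\T$, and $u_{n_0}(x+iy)\to u_{n_0}(x)$ uniformly as $y\to0$. So the first term is at least $L-\ep/4$ for large $k$. Finally, $\log(\sigma_n/r_0)\le C(1+\log(N/n))$ by (\ref{reg}). By Lemma \ref{orb} the mean of $h(y)+h(-y)$ over each of $[r_0,2r_0]$ and $[3r_0,4r_0]$ is at most $C\Omega_N$. Pick $y_1$ and $y_2$ in these intervals with $h(\pm y_i)\le C\Omega_N$. Then the last term is at most $\ep/4$ in modulus for large $k$.

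By (\ref{inv}), $u_{2N}\ge\cE_qu_{2N}-C_0\delta$. Thus $u_{2N}\ge L-\ep$ on the four lines, and there (\ref{up}) gives $\varphi_N\ge L-3\ep$. This is (i).

As for (ii), we get from (\ref{appr}), (\ref{mass}) and Lemma \ref{pav} that
$$\partial[u_{2N}]\le m_N+\tfrac14,\qquad\partial[u_N]\ge-\tfrac14 .$$
Hence both $\partial[u_{2N}]$ and $\partial[\varphi_N]$ are at most $2m_N+1\le\omega_0$. \hfill$\square$

\section{Descent to the real line.}

To a barrier we attach the two numbers
$$\Phi=[\varphi_n](y_1),\qquad U=[u_{2n}](y_1).$$
Barriers are stable under perturbations. Indeed, the last part of Lemma \ref{ext} and the bound $r\ge e^{-cn}$ give at once the following.

\begin{lemma}\label{transfer}
Let $B,B'\in\cU$ and $\|B-B'\|_\infty\le e^{-2\Lambda n}$. If $B$ has a barrier of type $(n,r,\ell,\omega)$, then the same lines form a barrier of type $(n,r,\ell-\ep,\omega+1)$ for $B'$. The two values of $\Phi$ differ by at most $6e^{-n}$.
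\end{lemma}

The main step doubles the scale and moves the lines inward, with almost no increase of $\omega$.

\begin{lemma}\label{step}
There is a constant $C_1$ with the following property. Let $B\in\cU$ have a barrier of type $(n,r,\ell,\omega)$. Let $e^{-2cn}\le r'\le r/T$, let $R\ge1$ be an integer, and suppose that
\begin{equation}\label{loss}
\ell':=\ell-e^{-cn}-C_1\Big(\frac Rn+\omega r+\omega\beta_R+\frac\omega R\log\frac r{r'}\Big)\ge L-10\ep .
\end{equation}
Then $B$ has a barrier of type $(2n,r',\ell',\omega+e^{-cn})$ whose numbers $\Phi',U'$ satisfy
\begin{equation}\label{PhiU}
|\Phi'-\Phi|\le4\omega r+e^{-cn},\qquad U'\le\tfrac12(U+\Phi)+e^{-cn}.
\end{equation}
\end{lemma}
\noindent{\it Proof.} We have $r'\le\rho_{2n}/4$ by (\ref{reg}). We work with the holomorphic cocycle $B^{[n]}$ and write
$$v_m=u_m^{[n]},\qquad\psi_m=\varphi_m^{[n]},\qquad\cL(x+iy)=L_1\big(B^{[n]}(\cdot+iy)\big).$$
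The function $[\cL]=\lim_m[v_m]$ is even and convex on $[-\rho_n,\rho_n]$. By (\ref{appr}), the passage between $u_m$ and $v_m$, $m\le4n$, costs $O(e^{-n})$. Since $r,r'\ge e^{-2cn}$, an error $O(e^{-5cn})$ in values produces an error $O(e^{-3cn})$ in difference quotients.

1. {\it The old lines.} On them $\psi_n\ge\ell-3e^{-n}\ge L-11\ep$, so Lemma \ref{ap} applies. It shows that $\psi_{2n}\ge\ell-O(e^{-5cn})$ there. Also, at $y=y_1,y_2$,
\begin{equation}\label{old}
[\cL]=[\psi_n]+O(e^{-5cn}),\qquad[v_{4n}]=\tfrac12\big([v_{2n}]+[\psi_n]\big)+O(e^{-5cn}).
\end{equation}
For the second relation we used the identity $v_{4n}=\frac12(v_{2n}+\psi_{2n})$ and (\ref{ap1}). Hence by (ii)
\begin{equation}\label{slopes}
\partial[\cL]\le\omega+O(e^{-3cn}),\qquad\partial[v_{4n}]\le\omega+O(e^{-3cn}).
\end{equation}
Let $\mu$ be the restriction of $\Delta v_{4n}$ to $|\im z|<y_1$. By (\ref{mass}) and (\ref{slopes}), its mass is at most $2\omega$.

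2. {\it The new lines.} The function $\psi_{2n}=2v_{4n}-v_{2n}$ is continuous on $S(y_1)$ and satisfies $\Delta\psi_{2n}\le2\mu$ inside. The Green function of the planar strip $|\im z|<y_1$ does not exceed that of the half-plane $\im z>-y_1$. Hence it is at most $(4\pi)^{-1}\log(1+64r^2/|z-\zeta|^2)$. Summing over the periods and using the minimum principle, we get
$$\psi_{2n}(z)\ge\ell-O(e^{-5cn})-\frac1{2\pi}\int K_{8r}(z-\zeta)\,d\mu(\zeta),\qquad z\in S(y_1).$$
Apply $\cE_R$ to both sides. By (\ref{inv}), $\psi_{2n}\ge\cE_R\psi_{2n}-CR/n$. So (\ref{orb1}) gives
$$\psi_{2n}(x+iy)\ge\ell-O(e^{-5cn})-C\Big(\frac Rn+\omega r+\omega\beta_R\Big)-\frac{h(y)}R,$$
$$h(y)=\int\log\Big(1+\frac{64r^2}{(y-\im\zeta)^2}\Big)d\mu(\zeta).$$
By Lemma \ref{orb} there are $y_1'\in[r',2r']$ and $y_2'\in[3r',4r']$ with $h(\pm y_i')\le C\omega\log(r/r')$. Note that $y_2'\le r\le y_1$. With a suitable $C_1$, both $\psi_{2n}$ and $\varphi_{2n}$ are at least $\ell'$ on the four new lines. This is (i).

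3. {\it The new slopes.} By (\ref{loss}), Lemma \ref{ap} applies to $B^{[n]}$ on the new lines, with $2n$ in place of $n$. Thus
\begin{equation}\label{new}
[\psi_{2n}]=[\cL]+O(e^{-5cn})\quad\mbox{at }y=y_1',y_2' .
\end{equation}
By convexity, the difference quotients of $[\cL]$ and $[v_{4n}]$ over $[y_1',y_2']$ do not exceed those over $[y_1,y_2]$. Now (ii) follows from (\ref{slopes}) and (\ref{new}).

Convexity also gives
$$0\le[\cL](y_1)-[\cL](y_1')\le y_1\,\partial[\cL]\le4\omega r,\qquad[v_{4n}](y_1')\le[v_{4n}](y_1).$$
Together with (\ref{old}) and (\ref{new}) this proves (\ref{PhiU}). \hfill$\square$

\medskip
Fix a small $\delta>0$. It has to satisfy the condition of Lemma \ref{first} and two more conditions of the form $C\delta\le\ep$, which appear below. Then fix $k,N,r_0,\omega_0$ as in that lemma, with $k$ so large that $\sum_{n\ge N}e^{-cn}\le\delta$. Put
$$n_j=2^jN,\qquad r_j=r_0T^{-j},\qquad j\ge0 .$$

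\begin{lemma}\label{descent}
Let $B\in\cU$ have a barrier of type $(n_J,r,\ell,\omega)$ with $r\le r_J$, $\ell\ge L-9\ep$ and $\omega\le\omega_0+4$. Then for every $j\ge J$ it has a barrier of type $(n_j,rT^{J-j},\ell-\ep,\omega+1)$. The number $\Phi$ of the original barrier satisfies
\begin{equation}\label{limit}
|2L_1(B)-\Phi|\le C(\omega_0r+e^{-cn_J}).
\end{equation}
\end{lemma}
\noindent{\it Proof.} Apply Lemma \ref{step} repeatedly, dividing $r$ by $T$ each time. The lower bound for $r'$ is preserved, since $e^{-cn}/T\ge e^{-2cn}$. At the scale $n_j$ take for $R$ the largest denominator $R_j$ not exceeding $2^{j/2}q_k$. Then $\beta_{R_j}=0$.

The total increase of $\omega$ is at most $\delta$, so $\omega$ stays below $6\omega_0$. A denominator $q_m$, $m\ge k$, occurs as $R_j$ at most $1+2\log_2(q_{m+1}/q_m)$ times. Consequently
$$\sum_j\frac1{R_j}\le C\cB_k,\qquad\sum_j\frac{R_j}{n_j}\le\delta\sum_j2^{-j/2},\qquad\sum_jr_j\le2r_0 .$$
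By (\ref{small}), the total decrease of $\ell$ is at most $C\delta$, and we require that $C\delta\le\ep$. So (\ref{loss}) holds at every step, and the first claim follows.

Let $\Phi_j,U_j$ be the numbers attached to these barriers. By (\ref{PhiU}), $\Phi_j$ tends to a limit $\Phi_\infty$, and
$$|\Phi_\infty-\Phi|\le C(\omega_0r+e^{-cn_J}),\qquad\limsup_{j\to\infty}U_j\le\Phi_\infty .$$
It remains to identify $\Phi_\infty$. The heights of the lines tend to zero. So Lemma \ref{usc} applied at $B$, the first claim of Lemma \ref{ext} and (\ref{inv}) give $\Phi_\infty\le2L_1(B)$. On the other hand, by subadditivity, (\ref{appr}) and the monotonicity of $[u^{[n_j]}_{2n_j}]$,
$$2L_1(B)\le[u_{2n_j}](0)\le U_j+4e^{-n_j}.$$
Hence $\Phi_\infty=2L_1(B)$. \hfill$\square$

\begin{prop}\label{holder}
The exponent $L_1$ is H\"older continuous on the set $\cU_0=\{B\in\cU:\|B-A\|_\infty\le e^{-2\Lambda N}\}$.
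\end{prop}
\noindent{\it Proof.} Let $B,B'\in\cU_0$ and $\tau=\|B-B'\|_\infty>0$. As $L_1$ is bounded on $\cU_0$, we may assume that $\tau$ is small. Choose $n=n_J$ with
$$e^{-4\Lambda n}<\tau\le e^{-2\Lambda n},$$
so that $J$ is large. By Lemmas \ref{first} and \ref{transfer}, $B$ has a barrier of type $(N,r_0,L-4\ep,\omega_0+1)$. By Lemma \ref{descent} it then has one of type $(n/2,r_{J-1},L-5\ep,\omega_0+2)$.

Now make one long step. Let $\eta=\min\{c,\delta^2/\omega_0\}$, and apply Lemma \ref{step} with
$$r'=e^{-\eta n},\qquad R=\lceil\delta n\rceil .$$
For large $J$ we have $r'\le r_J$, because $r_J$ decays only like a power of $n$. The decrease of $\ell$ in (\ref{loss}) is at most
$$e^{-cn/2}+C\Big(\delta+\omega_0r_{J-1}+\omega_0\beta_R+\frac{\omega_0\eta}\delta\Big).$$
For large $J$ this is at most $C\delta$, and we again require that $C\delta\le\ep$. Thus $B$ has a barrier of type $(n,e^{-\eta n},L-6\ep,\omega_0+3)$.

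By Lemma \ref{transfer}, $B'$ has a barrier of type $(n,e^{-\eta n},L-7\ep,\omega_0+4)$, and the two values of $\Phi$ differ by at most $6e^{-n}$. Applying (\ref{limit}) to both cocycles, we find
$$|L_1(B)-L_1(B')|\le C\omega_0e^{-\eta n}\le C\omega_0\,\tau^{\eta/(4\Lambda)} .$$
The proposition is proved. \hfill$\square$

\section{Proofs of the theorems.}

\noindent{\it Proof of Theorem \ref{t2}.} A weight is increasing and subadditive, so the functions with $\sum|\hat f(k)|e^{w(|k|)}<\infty$ form a Banach algebra. Hence $A\mapsto\wedge^iA$ maps $\cP(w,M)$ into some $\cP(w,M')$, and this map is Lipschitz in the uniform metric. The top exponent of $\wedge^iA$ is $\Sigma_i=L_1+\dots+L_i$, and the next one is smaller by $L_i-L_{i+1}$. So the H\"older statement follows from Proposition \ref{holder}.

Call $i$ a {\it break} if $i=0$, or $i=d$, or $L_i(A)>L_{i+1}(A)$. For a break the function $\Sigma_i$ is continuous at $A$; here $\Sigma_0=0$ and $\Sigma_d(B)=\int\log|\det B|$. Any other $i$ lies between two consecutive breaks. For every $B$ the sequence $\Sigma_i(B)$ is concave in $i$. So it is bounded below by the linear interpolation between the two breaks, with equality at $B=A$. Thus $\Sigma_i$ is lower semicontinuous at $A$. It is upper semicontinuous by Lemma \ref{usc}. All exponents are therefore continuous.

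In case (a) we have $\cB_k\le C/q_k$, and (\ref{reg}) shows that $\sum q_k\rho(q_k)$ diverges together with $\int^\infty\rho(t)\,dt$. Substitute $t=w(r)$. Since $\gamma_1\le rw'/w\le\gamma_2$ almost everywhere, the latter integral is comparable to $\int^\infty w^2r^{-2}dr$.

In case (b) we have $\rho(t)=b^st^{1-s}$ and $\cB_k\le C\sum_{m\ge k}q_m^{1-s}\le Cq_k^{1-s}$. So the terms of (\ref{main}) are bounded away from zero. \hfill$\square$

\medskip
\noindent{\it Proof of Theorem \ref{t1}.} On a bounded subset of $G^2$,
$$\|\hat A(k)\|\le\inf_jC^{j+1}(j!)^2|2\pi k|^{-j}\le C'e^{-2b\sqrt{|k|}},\qquad k\ne0,$$
with some $b>0$. So the set lies in $\cP(w,M)$ with $w(r)=b\sqrt r$, for which $\rho(t)=b^2/t$. Since $q_{m+2}\ge2q_m$, the assumption on $\alpha$ gives $\cB_k\le Ck/q_k$. The series (\ref{main}) then dominates a multiple of the harmonic series, and Theorem \ref{t2} applies. \hfill$\square$

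\medskip
\noindent{\bf Remark 1.} Condition (\ref{sdc}) implies $q_{k+1}\le Cq_k\log^\tau(1+q_k)$. Hence $\log q_k=O(k\log k)$ and $\log(q_{k+1}/q_k)=O(\log k)$. Thus Theorem \ref{t1} covers all the frequencies of Theorem A.

\medskip
\noindent{\bf Remark 2.} Consider the Schr\"odinger operator
$$(H\xi)_j=\xi_{j+1}+\xi_{j-1}+V(x+j\alpha)\xi_j$$
with a real potential $V\in G^2$ and $\alpha$ as in Theorem \ref{t1}. Its Lyapunov exponent $L(E)$ is continuous on $\mathbb{C}$, and it is H\"older continuous in a complex neighborhood of every $E_0$ with $L(E_0)>0$. No largeness or nondegeneracy of $V$ is needed. Let $\mathcal N$ be the density of states measure. The Thouless formula $L(E)=\int\log|E-E'|\,d\mathcal N(E')$, valid for all complex $E$ [16], gives for real $E$ and $t>0$
$$\mathcal N([E-t,E+t])\le\frac2{\log2}\big(L(E+it)-L(E)\big).$$
So the integrated density of states is H\"older continuous near every real $E_0$ with $L(E_0)>0$.

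\medskip
\noindent{\bf Remark 3.} For frequencies of bounded type, Theorems \ref{t1} and B together give the complete answer in the Gevrey scale: continuity holds if and only if $s\le2$. We do not prove that the integral condition in Theorem \ref{t2}(a) is necessary for general weights. Nor does Theorem \ref{t1} cover every Diophantine frequency, since (\ref{main}) fails for $s=2$ when $q_{k+1}\ge q_k^\tau$ with $\tau>1$ for all large $k$.

\section{Appendix.}

$1^0.$ {\it Proof of Lemma \ref{ap}.} Let $M_0,M_1,\dots$ be invertible matrices and $P_k=M_k\cdots M_0$. Suppose that the second singular value of each $M_k$ is at most $\kappa\|M_k\|$, and that
$$\|M_{k+1}M_k\|\ge\theta\|M_{k+1}\|\,\|M_k\|,\qquad0<\theta\le1,\quad\kappa\le\theta^2/10 .$$
We claim that
\begin{equation}\label{apm}
\Big|\log\frac{\|P_{k+1}\|}{\|P_k\|}-\log\frac{\|M_{k+1}M_k\|}{\|M_k\|}\Big|\le\frac{10\kappa}{\theta^2},\qquad k\ge0 .
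\end{equation}

Normalize so that $\|M_k\|=1$, and put $P_{-1}=I$. Assume that $\|P_k\|\ge\frac\theta2\|P_{k-1}\|$, which is true for $k=0$. Write $M_k=ef^*+Z$ with unit vectors $e,f$ and $\|Z\|\le\kappa$. Then
$$P_k=eh^*+ZP_{k-1},\qquad h=P_{k-1}^*f,\qquad\|ZP_{k-1}\|\le\frac{2\kappa}\theta\|P_k\| .$$
So $|h|$ differs from $\|P_k\|$ by at most $2\kappa\theta^{-1}\|P_k\|$, and $\|P_{k+1}\|$ differs from $|M_{k+1}e|\,|h|$ by at most the same amount. Also $|M_{k+1}e|$ differs from $\|M_{k+1}M_k\|$ by at most $\kappa$. Therefore
$$\Big|\frac{\|P_{k+1}\|}{\|P_k\|}-\|M_{k+1}M_k\|\Big|\le\frac{5\kappa}\theta\le\frac\theta2 .$$
This continues the induction and proves (\ref{apm}).

Now take $M_k=B_n(x+kn\alpha)$. By (\ref{inv}) and (\ref{up}), $L-11\ep\le u_n\le L+\ep$. The ratio of the first two singular values of $M_k$ is determined by $\|\wedge^2M_k\|/\|M_k\|^2$. So the assumptions hold with
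$$\theta=e^{-12\ep n},\qquad\kappa=e^{-(10c-23\ep)n},\qquad\kappa/\theta^2\le e^{-5cn}.$$
By (\ref{apm}), for $k\ge1$,
$$\frac1n\log\frac{\|B_{(k+1)n}(x)\|}{\|B_{kn}(x)\|}=\varphi_n(x+(k-1)n\alpha)+O(e^{-5cn}).$$
The half-sum of these relations for $k=2,3$ is (\ref{ap1}). Integrating in $x$ and averaging over $k$ gives (\ref{ap2}). \hfill$\square$

\medskip
$2^0.$ {\it Proof of Lemma \ref{orb}.} Let the points of a set $Y\subset\mathbb{R}$ be at mutual distances at least $a$, and order them by their distance from $-x$. The $i$-th point after the nearest one is at distance at least $ia/2$. Since $\int_0^\infty\log(1+t^2/s^2)\,ds=\pi t$, we get
\begin{equation}\label{sep}
\sum_{\xi\in Y}\log\Big(1+\frac{\sigma^2}{|x+iy+\xi|^2}\Big)\le\log\Big(1+\frac{\sigma^2}{y^2}\Big)+\frac{2\pi\sigma}a .
\end{equation}
For the set $\{j\alpha+m:0\le j<q_k,\ m\in\mathbb{Z}\}$ one can take $a=1/(2q_k)$. This proves (\ref{orb1}) for $R=q_k$.

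Let $q_k<R<q_{k+1}$ and $\sigma'=\min\{\sigma,1/q_{k+1}\}$. A termwise comparison shows that
$$K_\sigma(x+iy)\le K_{\sigma'}(x+iy)+K_\sigma(x+i\sigma').$$
To the first term apply (\ref{sep}) with $a=1/(2q_{k+1})$. Its average is at most $R^{-1}(4\pi+\log(1+\sigma^2/y^2))$. For the second term, cover the range $0\le j<R$ by at most $2R/q_k$ blocks of length $q_k$. Its average is then at most $8\pi\sigma+2q_k^{-1}\log(1+q_{k+1}^2)$. This proves (\ref{orb1}).

Finally, the mean of $\log(1+\sigma^2/y^2)$ over an interval of length $r$ is largest when the interval is centered at zero. It is therefore at most
$$\frac2r\int_0^{r/2}\log\frac{2\sigma^2}{y^2}\,dy\le5+2\log\frac\sigma r .$$
The lemma is proved. \hfill$\square$

\section{References}

\noindent 1. {\it Goldstein M., Schlag W.} H\"older continuity of the integrated density of states for quasi-periodic Schr\"odinger equations and averages of shifts of subharmonic functions // Ann. Math. 2001. V.154. P.155--203.

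\noindent 2. {\it Bourgain J., Jitomirskaya S.} Continuity of the Lyapunov exponent for quasiperiodic operators with analytic potential // J. Stat. Phys. 2002. V.108. P.1203--1218.

\noindent 3. {\it Avila A., Jitomirskaya S., Sadel C.} Complex one-frequency cocycles // J. Eur. Math. Soc. 2014. V.16. P.1915--1935.

\noindent 4. {\it Wang Y., You J.} Examples of discontinuity of Lyapunov exponent in smooth quasiperiodic cocycles // Duke Math. J. 2013. V.162. P.2363--2412.

\noindent 5. {\it Klein S.} Anderson localization for the discrete one-dimensional quasi-periodic Schr\"odinger operator with potential defined by a Gevrey-class function // J. Funct. Anal. 2005. V.218. P.255--292.

\noindent 6. {\it Cheng H., Ge L., You J., Zhou Q.} Global rigidity for ultra-differentiable quasiperiodic cocycles and its spectral applications // Adv. Math. 2022. V.409. 108679.

\noindent 7. {\it Ge L., Wang Y., You J., Zhao X.} Transition space for the continuity of the Lyapunov exponent of quasiperiodic Schr\"odinger cocycles // arXiv:2102.05175.

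\noindent 8. {\it Wang X.} Continuity of Lyapunov exponent for quasi-periodic Gevrey cocycles // Preprint.

\noindent 9. {\it Pavlov B.S.} On nonselfadjoint Schr\"odinger operator I, II // Problems of Mathematical Physics. LGU. 1966. V.1. P.102--132; 1967. V.2. P.135--157.

\noindent 10. {\it Carleson L.} Sets of uniqueness for functions regular in the unit circle // Acta Math. 1952. V.87. P.325--345.

\noindent 11. {\it Egorova I., Golinskii L.} On limit sets for the discrete spectrum of complex Jacobi matrices // Mat. Sbornik. 2005. V.196. No.6. P.43--70.

\noindent 12. {\it Avila A.} Global theory of one-frequency Schr\"odinger operators // Acta Math. 2015. V.215. P.1--54.

\noindent 13. {\it Dyn'kin E.M.} The pseudoanalytic extension // J. Anal. Math. 1993. V.60. P.45--70.

\noindent 14. {\it Duarte P., Klein S.} Lyapunov Exponents of Linear Cocycles: Continuity via Large Deviations. Atlantis Press. 2016.

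\noindent 15. {\it Furman A.} On the multiplicative ergodic theorem for uniquely ergodic systems // Ann. Inst. H. Poincar\'e Probab. Statist. 1997. V.33. P.797--815.

\noindent 16. {\it Craig W., Simon B.} Subharmonicity of the Lyaponov index // Duke Math. J. 1983. V.50. P.551--560.

\noindent 17. {\it You J., Zhang S.} H\"older continuity of the Lyapunov exponent for analytic quasiperiodic Schr\"odinger cocycle with weak Liouville frequency // Ergodic Theory Dynam. Systems. 2014. V.34. P.1395--1408.

\end{document}
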